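\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title[Stability of sectional-hyperbolic attractors]{Structural stability with parameters for sectional-hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C20; Secondary: 37D30, 37C70}
\keywords{Sectional-hyperbolic set, Structural stability, Moduli, Flow.}

\begin{document}

\begin{abstract}
We prove that a robustly transitive attractor with singularities, all hyperbolic, is structurally stable up to finitely many real parameters if and only if it is sectional-hyperbolic with two-dimensional central bundle. The number of parameters is then twice the number of singularities.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
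A basic problem in dynamics is to describe the periodic and homoclinic orbits of a system and to tell how they change under perturbation. For hyperbolic attractors they do not change at all, because these attractors are structurally stable. Conversely, structural stability forces hyperbolicity \cite{ma}, \cite{h}. Attractors with singularities require a different answer. The geometric Lorenz attractor \cite{abs}, \cite{gw} is not structurally stable, but Guckenheimer and Williams \cite{gw} showed that it is stable up to two real parameters, which record the itineraries of the two separatrices of its singularity (see also \cite{ra}, \cite{ro}).

Morales, Pacifico and Pujals \cite{mpp} identified the structure behind this example, and Metzger and Morales \cite{memo} extended it to higher dimensions under the name of {\em sectional hyperbolicity}. Much of the hyperbolic theory has since been carried over. Bautista and Morales \cite{bm} found periodic orbits in the attracting sets of dimension three. Arbieto, Morales and L\'opez \cite{aml} found a nontrivial homoclinic class in every sectional-hyperbolic Lyapunov stable set. Expansiveness was proved in \cite{appv}, \cite{pyyz}, and Crovisier and Yang \cite{cy} proved robust transitivity of the attractors for an open and dense set of flows. The stability theorem itself has been missing. The results known to us concern particular models, such as the geometric Lorenz attractor or the singular horseshoe \cite{lp}, and use their explicit return maps. Here we prove a general stability theorem together with its converse. The statements need some definitions.

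A {\em flow} is a $C^1$ vector field $X$ on a closed Riemannian manifold $M$, with flow maps $X_t$. Flows are given the $C^1$ topology. A compact invariant set $\Lambda$ is {\em attracting} if $\Lambda=\bigcap_{t\ge0}X_t(U)$ for a compact neighbourhood $U$ along whose boundary $X$ points inward. We fix $U$ and put $\Lambda_Y=\bigcap_{t\geq0}Y_t(U)$ for $Y$ near $X$. We call $\Lambda$ an {\em attractor} if it is transitive and is not a single orbit. It is {\em robustly transitive} if $\Lambda_Y$ is an attractor for all $Y$ near $X$.

The set $\Lambda$ is {\em sectional-hyperbolic} if its singularities are hyperbolic and there is a continuous invariant dominated splitting $T_\Lambda M=E\oplus F$, with $\dim F\ge2$, such that $DX_t$ contracts $E$ and expands the area of all planes in $F$, both at a uniform exponential rate. We call $F$ the {\em central bundle}. A singularity $\sigma\in\Lambda$ is {\em Lorenz-like} if $\dim W^s(\sigma)=\dim E+1$. In an attractor every singularity is Lorenz-like (see \cite[Section 2]{cy}). If moreover $\dim F=2$, then $W^u(\sigma)\setminus\{\sigma\}$ consists of two orbits, the {\em separatrices} of $\sigma$.

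Two flows $Y,Z$ near $X$ are {\em $\epsilon$-equivalent} if some homeomorphism $\Lambda_Y\to\Lambda_Z$ sends oriented orbits to oriented orbits and moves no point by more than $\epsilon$. In the spirit of \cite{gw} and \cite{p}, we say that $\Lambda$ is {\em stable with $m$ parameters} if there are a neighbourhood $\cU$ of $X$ and a continuous map $\kappa:\cU\to\R^m$ with the following property. For every $Y_0\in\cU$ and $\epsilon>0$, any two flows $Y,Z$ close enough to $Y_0$ with $\kappa(Y)=\kappa(Z)$ are $\epsilon$-equivalent. For $m=0$ this is the usual stability of hyperbolic attractors.

Our main result is the following.

\begin{theorem}\label{ThA}
Let $\Lambda$ be a robustly transitive attractor with $k\geq1$ singularities, all hyperbolic. Then $\Lambda$ is stable with finitely many parameters if and only if it is sectional-hyperbolic and $\dim F=2$. In that case the least possible number of parameters is $2k$.
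\end{theorem}

Stability follows from a classification of all nearby flows, which does not require transitivity. For $\xi\in\R^{2k}$ we write $|\xi|=\max|\xi_i|$.

\begin{theorem}\label{ThB}
Let $\Lambda$ be a sectional-hyperbolic attracting set of $X$ with $\dim F=2$ and with $k$ singularities, all Lorenz-like. There are $C^\infty$ vector fields $V_1,\dots,V_{2k}$, numbers $\epsilon_0,\xi_0>0$ and a neighbourhood $\cU$ of $X$ such that:
\begin{enumerate}
\item For all $Y,Z\in\cU$ there is exactly one $\xi=\xi(Y,Z)$ with $|\xi|\le\xi_0$ for which $Y$ is $\epsilon_0$-equivalent to $Z+\sum\xi_iV_i$.
\item The map $\kappa(Y)=\xi(Y,X)$ is continuous, and $Y,Z\in\cU$ are $\epsilon_0$-equivalent if and only if $\kappa(Y)=\kappa(Z)$.
\item $\Lambda$ is stable with $2k$ parameters, and not with fewer.
\end{enumerate}
\end{theorem}

Thus $2k$ numbers determine all the periodic and homoclinic orbits of $\Lambda_Y$. Taking $Z$ smooth in (1), we also see that $\Lambda$ is equivalent to an attracting set of a $C^\infty$ flow. By \cite{mpp}, Theorem \ref{ThB} applies to every robustly transitive attractor with singularities in dimension three. By \cite{t}, it applies to the Lorenz equations at the classical parameters. In contrast, no finite number of parameters suffices for the higher-dimensional Lorenz attractors of \cite{bpv}. Our equivalences are defined on the attracting sets, and we do not extend them to neighbourhoods.

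The proof of Theorem \ref{ThB} uses no invariant foliation. It combines Shilnikov's cross form of return maps \cite{sh} with an order argument inspired by kneading theory \cite{gw}, \cite{mt}. A related description of the topological classes of piecewise expanding unimodal maps is given in \cite{bs}. The converse in Theorem \ref{ThA} relies on the connecting lemma and on \cite{aml}, \cite{memo}, \cite{zgw}.

\section{Proof}

\noindent
We begin with Theorem \ref{ThB}, and assume its hypotheses until it is proved. The letters $Y,Z$ denote flows in a neighbourhood of $X$, which will be reduced finitely many times. All constants are independent of $Y$ and $Z$.

Choose the metric so that $E$ and $F$ are almost orthogonal, and extend these bundles continuously to a neighbourhood of $\Lambda$. Given $\beta>0$, the usual cone argument provides $c,\lambda>0$ and neighbourhoods of $\Lambda$ and $X$ in which the following hold along orbit arcs of large duration $\tau$.
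\begin{enumerate}
\item[(a)] $DZ_\tau$ sends vectors at angle $\ge\beta$ from $E$ to vectors at angle $<\beta$ from $F$.
\item[(b)] $DZ_\tau$ multiplies the area of planes at angle $\ge\beta$ from $E$ by at least $ce^{\lambda\tau}$.
\item[(c)] $DZ_{-\tau}$ multiplies the length of vectors at angle $\ge\beta$ from $F$ by at least $ce^{\lambda\tau}$.
\end{enumerate}
The field $Z$ is bounded and invariant under its own flow. By (c), it therefore makes an angle less than $\beta$ with $F$ at all regular points of $\Lambda_Z$.

A {\em section} is a smooth disc with coordinates $(u,s)\in\R\times\R^{\dim E}$ such that the frame $(Z/\|Z\|,\partial_u,\partial_s)$ is almost orthonormal, with its first two vectors almost in $F$ and the others almost in $E$. Here and above, ``almost'' means up to an error of $10^{-4}$. On sections we use the norm $\max(|u|,|s|)$. The first lemma is a standard estimate (compare \cite{appv}).

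\begin{lemma}\label{l.hyp}
For every $B\geq1$ there is $T(B)$ with the following property. Suppose that an orbit arc of $Z$ near $\Lambda$, of duration at least $T(B)$, joins points $w,w'$ of two sections, and that $\|Z(w')\|\le B\|Z(w)\|$. Then the derivative $(\delta u,\delta s)\mapsto(\delta u',\delta s')$ of the holonomy satisfies
\begin{equation}\label{e.hyp}
\max(|\delta u|,|\delta s'|)\le\tfrac1{10}\max(|\delta u'|,|\delta s|).
\end{equation}
\end{lemma}

\begin{proof}
Take $\beta=1/100$. Let $\tau$ be the duration and let $v,v'$ be the two vectors.

To bound $\delta u$ we may assume $|\delta s|\le10|\delta u|$. The plane spanned by $Z(w)$ and $v$ is then at angle greater than $\beta$ from $E$. Its image is spanned by $Z(w')$ and $v'$. By (a), $\|v'\|\le2|\delta u'|$. By (b), $\|Z(w')\|\|v'\|\ge\frac c2e^{\lambda\tau}\|Z(w)\|\|v\|$. So $|\delta u'|\ge10|\delta u|$ for large $\tau$.

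To bound $\delta s'$ we may assume $|\delta u'|\le10|\delta s'|$. Then $v'$ is at angle greater than $\beta$ from $F$. By (a) and (c), $DZ_{-\tau}v'$ is close in direction to $E$ and much longer than $v'$. It differs from $v$ by a multiple of $Z(w)$, so $|\delta s|\ge10|\delta s'|$.
\end{proof}

Next we look at the singularities. Around each of them take smooth coordinates $(x,y,z)\in\R\times\R\times\R^{\dim E}$, centred at it, in which the linear part of $X$ is $\operatorname{diag}(\lambda_1,-\lambda_2,A)$ with
$$
\lambda_1>0,\qquad \langle Az,z\rangle\le-\lambda_3|z|^2,\qquad 0<\lambda_2<\lambda_3 .
$$
We may suppose that the metric is Euclidean there. For small $r$ consider the {\em box} $Q=\{|x|,|y|,|z|\le r\}$. Orbits leave it only through the faces $x=\pm r$. For a small $\alpha>0$, independent of $r$, we have the {\em entry} and {\em exit sections}
$$
\{y=\pm r,\ |x|,|z|\le\alpha r\},\qquad \{x=\pm r,\ |y|,|z|\le\alpha r\},
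$$
with coordinates $(u,s)=(x,z)$ and $(u,s)=(y,z)$ respectively. We fix $r$ so small that the following hold for all $Z$ near $X$.
\begin{itemize}
\item Each of the $2k$ separatrices first leaves its box near the centre of an exit section. We number them by $i$ and denote this point by $p_i(Z)=(y_i(Z),z_i(Z))$.
\item The local stable manifold of the singularity cuts each entry section in a graph $u=\varphi_Z(s)$ near $u=0$. We put $\psi_Z(u,s)=u-\varphi_Z(s)$. The sign of $\psi_Z$ decides the face through which the orbit leaves.
\item Orbits of $\Lambda_Z$ enter $Q$ through the faces $y=\pm r$, with $|z|\le\alpha r/2$. This holds because $Z$ is nearly tangent to $F$ on $\Lambda_Z$.
\item Inequality \eqref{e.hyp} holds for all arcs near $\Lambda$ from an exit section to an entry section. Indeed, the speeds on these sections are comparable uniformly in $r$, while the duration of such arcs tends to infinity as $r\to0$.
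\end{itemize}

\begin{lemma}\label{l.box}
There is $a>0$ with the following property. Fix an entry section $y=\nu r$, $\nu=\pm1$, and an exit section $i$ of the same box. Orbits crossing $Q$ from the former to the latter leave with $\nu(u'-y_i(Z))>0$. For each $s$, and each $u'$ with $0<\nu(u'-y_i(Z))\le a$, exactly one of them enters at a point $(u,s)$ and leaves at a point $(u',s')$. Put $C^Z(u',s)=(u,s')$ in this case, and
$$
C^Z(u',s)=(\varphi_Z(s),z_i(Z))\qquad\text{if }\ \nu(u'-y_i(Z))\le0 .
$$
Then $C^Z$ is $\frac1{10}$-Lipschitz and depends continuously on $Z$. Its first component is monotone in $u'$, in a direction independent of $Z$.
\end{lemma}

\begin{proof}
Let the exit face be $x=\zeta r$. Since $\lambda_3>\lambda_2$, the cone $|\delta z|\le|(\delta x,\delta y)|$ is invariant under the variational equation in $Q$. The plane spanned by $Z$ and $\partial_x$ at an entry point lies in this cone. Hence the projection of its iterates to the $(x,y)$-plane never degenerates, and keeps its orientation. The relevant determinant is $-Z_y$ at the entry and $Z_x\,\partial u'/\partial u$ at the exit. So $\partial u'/\partial u$ has sign $\nu\zeta$.

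Fix $s$ and move $u$ from $\varphi_Z(s)$ in the direction $\zeta$. The exit point starts from $p_i(Z)$, and $u'$ moves strictly in the direction $\nu$. Choose $a$ so small that orbits with $0<|\psi_Z|\le a/10$ leave through the exit sections and take long enough for Lemma \ref{l.hyp} to apply. Then $u'$ moves at least ten times as fast as $u$, and so covers the required interval. By the implicit function theorem and \eqref{e.hyp}, $C^Z$ is $C^1$ on $\nu(u'-y_i(Z))>0$, with derivative bounded by $1/10$. Its extension is continuous and is constant in $u'$ on the other side. The remaining assertions follow, since $\varphi_Z$ and $p_i(Z)$ depend continuously on $Z$.
\end{proof}

In particular $\varphi_Z$ is $\frac1{10}$-Lipschitz. A visit of an orbit to $Q$ lasting more than $T_1$ will be called a {\em long passage}. We choose $T_1$ so large that every long passage in $\Lambda_Y$ begins on an entry section and ends within $a/2$ of some $p_i(Y)$. The exceptions are that the first passage of a separatrix has no beginning, and that the last passage of an orbit converging to a singularity has no end.

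We can now define the fields of Theorem \ref{ThB}. If $p_i(X)$ lies on the face $x=r$, put
$$
V_i=b(x)\chi(y,z)\,\partial_y .
$$
Here $0\le\chi\le1$ is a bump function equal to $1$ near $(y_i(X),z_i(X))$, and $b\ge0$ is supported in $(r-d,r)$ with integral $|X_x(p_i(X))|$. The face $x=-r$ is treated symmetrically. We take first the support of $\chi$, and then $d$, very small. In particular, the backward orbits of the points of $\operatorname{supp}V_i$ stay in the interior of $Q$ for a time $T_1+1$. Write $Z^\xi=Z+\sum\xi_iV_i$.

\begin{lemma}\label{l.par}
As long as $Z^\xi$ is near $X$, the graphs $\varphi_{Z^\xi}$ do not depend on $\xi$, and $p_i(Z^\xi)$ depends only on $\xi_i$, with
$$
|\partial y_i/\partial\xi_i-1|\le\tfrac1{10},\qquad|\partial z_i/\partial\xi_i|\le\tfrac1{10}.
$$
Moreover, $C^{Z^\xi}(u',s)$ is $\frac14$-Lipschitz in $\xi$.
\end{lemma}

\begin{proof}
The field $V_i$ only affects the final crossing of the slab $r-d\le x\le r$. Use $x$ as time in this slab and differentiate with respect to $\xi_i$. For a fixed entry point, the derivative of the exit point is
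$$
(e_1,e_2)=\Big(\int \frac{b\chi}{|Z_x|}\,dx,\ 0\Big)+O(d).
$$
Hence $|e_1|\le1.1$ and $|e_2|\le0.1$, and $|e_1-1|\le0.1$ along the separatrix. This proves the first assertions.

Now keep $(u',s)$ fixed with $\nu(u'-y_i)>0$, and let $(\dot u,\dot s')$ be the derivative of $C^{Z^\xi}(u',s)$ in $\xi_i$. The derivative of the holonomy sends $(\dot u,0)$ to $(-e_1,\dot s'-e_2)$. By \eqref{e.hyp}, $|\dot u|\le0.11$ and $|\dot s'|\le0.21$. When $\nu(u'-y_i)<0$ the derivative is $(0,\partial z_i/\partial\xi_i)$. Since $y_i$ is strictly monotone in $\xi_i$, the Lipschitz bound follows.
\end{proof}

Our next task is to follow a regular orbit $\gamma\subset\Lambda_Y$ with the flow $Z$. Mark the points where the long passages of $\gamma$ begin and end. Between these passages, $\gamma$ never stays in a box for more than $T_1$, and its speed outside the boxes is bounded below. So we can add marks outside the boxes which divide the rest of $\gamma$ into arcs of uniformly bounded duration, each of which either joins an exit section to an entry section or is long enough for Lemma \ref{l.hyp} to apply. Through each added mark $w$ we put a section, the exponential image of a small disc in $\R e\oplus E_w$, where $e\in F_w$ is orthogonal to $Y(w)$. The arcs between consecutive marks are the {\em steps} of $\gamma$. A step is {\em singular} if it is a long passage, and {\em regular} otherwise.

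Number the marks consecutively and let $(u_n,s_n)$ be the coordinates on the $n$-th section. The holonomy of $Z$ along a regular step is defined on a disc of uniform size, and on a smaller uniform disc its derivative is close to that of the holonomy of $Y$ at the mark. By \eqref{e.hyp} and the inverse function theorem it can be written as
\begin{equation}\label{e.cross}
(u_n,s_{n+1})=C_n^Z(u_{n+1},s_n),
\end{equation}
for $(u_{n+1},s_n)$ within a uniform distance $\rho$ of their values at the marks. The map $C^Z_n$ has the properties listed at the end of Lemma \ref{l.box}. For a singular step we let $C_n^Z$ be the map of that lemma. Regular steps stay at a definite distance from the supports of the $V_i$. Taking $\rho$ small, we thus ensure that replacing $Z$ by $Z^\xi$ changes $C^Z_n$ only for singular steps.

If $\gamma$ is the $i$-th separatrix, it has a first mark $p_i(Y)$, numbered $0$. If $\gamma$ converges to a singularity, it has a last mark, numbered $N$, on an entry section. In these two cases we add, respectively, the conditions
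\begin{equation}\label{e.bdry}
s_0=z_i(Z),\qquad\qquad u_N=\varphi_Z(s_N).
\end{equation}
The marks solve \eqref{e.cross} and \eqref{e.bdry} when $Z=Y$. As $Y,Z\to X$, the right-hand sides for $Y$ and $Z$ become uniformly close. The contraction principle in the supremum norm therefore gives a unique solution within $\rho$ of the marks. Its distance from the marks tends to zero uniformly as $Y,Z\to X$.

This solution need not be an orbit of $Z$, because it may use the extended part of the maps in Lemma \ref{l.box}. To describe it, define a {\em chain} of $Z$ to be an oriented curve that follows orbits of $Z$, with the following extra freedom. After converging to a singularity from the entry section $y=\nu r$, it may leave along a separatrix. On reaching $p_i(Z)$ it may then slide a short distance in the direction $-\nu\partial_u$ before following the flow again. Such a slide is a {\em jump}, and its end is regarded as the point where the chain crosses the section. The solution above describes a chain, denoted by $\gamma^Z$. If $\gamma$ is a separatrix, we compare it with $\gamma^Z$ from its first mark on.

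Two oriented curves are {\em $\eta$-close} if they can be traversed simultaneously, with pauses allowed, while staying within distance $\eta$ of each other. Positions reached at the same moment are said to {\em correspond}.

\begin{lemma}\label{l.close}
There are $\eta_0,K,\delta_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] Given $\eta>0$, each $\gamma^Z$ is $\eta$-close to $\gamma$ if $Y,Z$ are close enough to $X$.
\item[(ii)] If a chain of $Z$ is $\eta_0$-close to a union of consecutive steps of $\gamma$, then it crosses their sections, near the corresponding positions, at points which are within $\rho$ of the marks and solve \eqref{e.cross} for these steps. If two $\eta$-close chains pass near a mark at corresponding moments, their crossing points are at most $K\eta$ apart.
\item[(iii)] An orbit of $Y$ which crosses a section within $\delta_0$ of its mark is $\eta_0/2$-close to the next step of $\gamma$, unless the section is an entry section and the two points are not strictly on the same side of the graph of $\varphi_Y$.
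\end{enumerate}
\end{lemma}

\begin{proof}
Regular steps have bounded duration and stay away from the singularities. For them the assertions follow by covering the step with flow boxes and using uniform transversality to the sections.

Passages through $Q$, including those which run through the singularity, have bounded length. They form a compact family, in which a passage is determined by the flow and its two ends. Hence they depend continuously on these data in the sense of $\eta$-closeness. On each side of the stable manifold, the exit point is a continuous function of the entry point, up to the boundary. This gives (i) and (iii). Finally, a chain close to a singular step enters and leaves $Q$ through the same sections as the step does. Its crossing points then solve \eqref{e.cross} by the definition of $C^Z$.
\end{proof}

From now on all chains $\gamma^Z$ are $\eta$-close to $\gamma$, where $\eta$ is very small compared with $\eta_0$, with $\delta_0/K$, and with a length $\ell$ that will be chosen independently of $\eta$. We say that $(Y,Z)$ is {\em matched} if, for every $i$, the $Z$-chain of the $i$-th separatrix of $Y$ starts at $p_i(Z)$. This amounts to $2k$ scalar equations. The central point is that these equations control all the other orbits.

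\begin{lemma}\label{l.order}
If $(Y,Z)$ is matched, then $\gamma^Z$ is an orbit of $\Lambda_Z$ for every regular orbit $\gamma\subset\Lambda_Y$. It is a separatrix, or converges to a singularity, exactly when $\gamma$ does.
\end{lemma}

\begin{proof}
Call a vector $(\delta u,\delta s)$ {\em horizontal} if $|\delta s|\le|\delta u|$. Suppose that two solutions of the $n$-th equation \eqref{e.cross} have a nonzero horizontal difference on the $n$-th section. The Lipschitz bound shows that their difference on the next section is horizontal and at least ten times larger. Changing $s_n$ alters the first component of $C_n$ by at most $|\delta u_n|/10$. So the sign of $\delta u$ is preserved or reversed according to the monotonicity of $C_n$ in $u_{n+1}$, and this rule is the same for all flows.

Consider a singular step of an orbit $\gamma$, from $y=\nu r$ to the $i$-th exit section. Let $w_0$ and $w'_0$ be the points where $\gamma$ and $\gamma^Z$ cross that exit section, and put
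$$
\Delta_0=w_0-p_i(Y),\qquad\Delta'_0=w'_0-p_i(Z).
$$
By Lemma \ref{l.box} both vectors are horizontal, and the $u$-component of $\Delta_0$ has sign $\nu$. Call the step {\em bad} if $\gamma^Z$ runs through the singularity in it. This means that either the $u$-component of $\Delta_0'$ has sign $-\nu$, which is a jump, or $\Delta_0'=0$. It suffices to show that no step is bad. Then $\gamma^Z$ is an orbit with the stated ends, and it lies in $\Lambda_Z$ because it stays in $U$.

Suppose that the step is bad, and let $\hat\gamma$ be the $i$-th separatrix of $Y$. As the pair is matched, $\hat\gamma^Z$ starts at $p_i(Z)$. As long as $\gamma$ remains $\eta_0/2$-close to $\hat\gamma$, Lemma \ref{l.close}(ii) shows that the four curves $\gamma,\hat\gamma,\gamma^Z,\hat\gamma^Z$ cross the $n$-th section of $\hat\gamma$ at points $w_n,\hat w_n,w_n',\hat w_n'$, which solve the equations of $\hat\gamma$ for the respective flows. Put $\Delta_n=w_n-\hat w_n$ and $\Delta'_n=w'_n-\hat w'_n$. Then $|\Delta_n-\Delta_n'|\le2K\eta$.

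\smallskip
{\em There are no jumps.} If there is one, $\Delta_0$ and $\Delta_0'$ are horizontal with $u$-components of opposite signs. By the first paragraph the same is true of $\Delta_n$ and $\Delta'_n$. Consequently
\begin{equation}\label{e.small}
10^n|\Delta_0|\le|\Delta_n|\le2K\eta .
\end{equation}
This cannot go on forever. By Lemma \ref{l.close}(iii), it stops only at an entry section on which $w_n$ and $\hat w_n$ are not strictly on the same side of the graph of $\varphi_Y$. This includes the case where $\hat w_n$ is the last mark of $\hat\gamma$.

Assume that $\Delta_n$ has positive $u$-component; the other case is symmetric. Since $\Delta_n$ is horizontal,
\begin{equation}\label{e.split}
\psi_Y(w_n)\ge0\ge\psi_Y(\hat w_n),\qquad 0.9|\Delta_n|\le\psi_Y(w_n)-\psi_Y(\hat w_n)\le 1.1|\Delta_n| .
\end{equation}
Both points are very near the graph, so they begin long passages and are marks of their own orbits. By \eqref{e.bdry} and the definition of $C^Z$, a chain enters on the graph of $\varphi_Z$ if its orbit enters on the graph of $\varphi_Y$, and it enters weakly on the same side as its orbit otherwise. Hence $\psi_Z(w_n')\ge0\ge\psi_Z(\hat w_n')$. But $\Delta_n'$ is horizontal with negative $u$-component, which gives $\psi_Z(w'_n)<\psi_Z(\hat w_n')$. This is a contradiction.

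\smallskip
{\em There are no bad steps.} We now know that $\Delta_0'=0$ for a bad step, and that no chain has jumps. Thus $\gamma^Z$ and $\hat\gamma^Z$ coincide as long as they follow the same steps, and $\Delta_n'=0$. So \eqref{e.small} holds again, and we arrive at \eqref{e.split}, up to symmetry. This time $w_n'=\hat w_n'$, which forces $\psi_Z(w_n')=\psi_Z(\hat w_n')=0$.

By \eqref{e.split}, one of $w_n,\hat w_n$ satisfies $|\psi_Y|\ge0.45|\Delta_0|$. It begins a singular step of its orbit. This step is bad, since its chain enters on the stable manifold. By Lemma \ref{l.box}, the step ends at distance at least $4.5|\Delta_0|$ from the separatrix. So every bad step produces another one whose value of $|\Delta_0|$ is at least $4.5$ times larger. These values are positive and bounded by $2K\eta$, which is absurd.
\end{proof}

We now turn the correspondence of orbits into a homeomorphism. Put $\epsilon_0=\eta_0/2$.

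\begin{lemma}\label{l.homeo}
If $Y$ and $Z$ are $2\epsilon_0$-equivalent, then $(Y,Z)$ is matched. If $(Y,Z)$ is matched, then there is an $\epsilon_0$-equivalence $h_{YZ}:\Lambda_Y\to\Lambda_Z$. When matched pairs $(Y,Z)$ converge to a pair $(Y_0,Y_0)$, the maps $h_{YZ}$ tend uniformly to the identity.
\end{lemma}

\begin{proof}
A $2\epsilon_0$-equivalence sends each singularity to its continuation and each separatrix to the corresponding one. By Lemma \ref{l.close}(ii), the image of a separatrix solves \eqref{e.cross} and \eqref{e.bdry}. By uniqueness it is the chain, so the pair is matched.

Suppose that $(Y,Z)$ is matched. Lemma \ref{l.order} and the same uniqueness, with the roles exchanged, show that $(Z,Y)$ is matched and that $(\gamma^Z)^Y=\gamma$, compatibly with corresponding positions.

A {\em path} of $Y$ is a chain in $\Lambda_Y$ without jumps which has infinite length in the future and, in the past, either has infinite length or starts at a singularity. Marking its orbits marks the path, and each passage through a singularity becomes a singular step. Replacing every orbit $\gamma$ of the path by $\gamma^Z$ gives an $\eta$-close path of $Z$, which solves \eqref{e.cross} for these new steps as well. By uniqueness,
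\begin{equation}\label{e.unique}
\text{this is the only path of $Z$ that is $\eta_0$-close to the given one.}
\end{equation}

It remains to synchronize the two paths. In each box let $L_Y(w)=L(w-\sigma_Y)$, where $L=x^2-y^2-|z|^2$ and $\sigma_Y$ is the singularity of $Y$. This function increases strictly along the paths of $Y$ in the box. Let $0\le\theta\le1$ be smooth, equal to $1$ near the singularities and supported in the interiors of the boxes. Let $\tilde X$ be a smooth vector field $C^0$-close to $X$. For nearby points $w,w'$ put
$$
\Omega(w,w')=\theta(w)\big(L_Z(w')-L_Y(w)\big)+(1-\theta(w))\langle\tilde X(w),\exp_w^{-1}w'\rangle .
$$
There is $\ell\le\epsilon_0/2$ such that, when $d(w,w')\le5\ell$, the function $\Omega$ increases strictly as $w'$ moves along a path of $Z$ and decreases strictly as $w$ moves along a path of $Y$. This is clear where $\theta\equiv1$. On the remaining compact set, the two derivatives at $w=w'$, $Y=Z=X$ equal $\pm(\theta\,dL(X)+(1-\theta)\langle\tilde X,X\rangle)$, and the claim follows by continuity.

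By compactness, the variation of $\Omega$ over an arc of length $\ell$ is bounded below, whereas $\Omega(w,w')$ is small if $d(w,w')\le\eta$. Also, for small $\eta$, corresponding positions on two $\eta$-close paths are determined up to an arc much shorter than $\ell$. Hence, for each $w$ on a path of $Y$, the equation $\Omega(w,w')=0$ has exactly one solution $w'$ on the associated path of $Z$ within length $\ell$ of the corresponding position. Near the start of a path, the inequality $\Omega(w,\sigma_Z)=-L_Y(w)\le0$ supplies the missing sign. Set $h_{YZ}(w)=w'$.

On a path through a singularity, $L_Y$ vanishes in the box only at that singularity, and likewise for $L_Z$. Therefore $h_{YZ}(\sigma_Y)=\sigma_Z$, and a point of $\gamma$ is sent into $\gamma^Z$, however $\gamma$ is prolonged to a path. The two monotonicities show that $h_{YZ}$ preserves the orientation of orbits. Solving the same equation for $w$ gives its inverse. It moves points by at most $\eta+\ell\le\epsilon_0$.

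Finally, let matched pairs $(Y_j,Z_j)$ converge to a matched pair $(Y,Z)$, with $w_j\to w$ and $h_{Y_jZ_j}(w_j)\to w'$. Parametrize the paths through these points by arc length. The length of a passage through a small ball around a singularity is bounded by a constant times the radius. So, by the Arzel\`a--Ascoli theorem, subsequences converge to $\eta$-close paths of $Y$ and $Z$. On them $w$ and $w'$ are within length $\ell$ of corresponding positions, and $\Omega(w,w')=0$. By \eqref{e.unique}, $w'=h_{YZ}(w)$. Constant sequences of pairs give the continuity of $h_{YZ}$, which is thus a homeomorphism. The last assertion follows because $h_{Y_0Y_0}$ is the identity.
\end{proof}

We are ready to prove the classification.

\begin{proof}[Proof of Theorem \ref{ThB}]
Let $\cU_1$ be the open neighbourhood of $X$ obtained so far. Choose $\xi_0$ and $\cU\subset\cU_1$ so that $Z^\xi\in\cU_1$ for $Z\in\cU$ and $|\xi|\le\xi_0$.

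Consider \eqref{e.cross} and \eqref{e.bdry} for the flow $Z^\xi$, along the $i$-th separatrix of $Y$ or along any path starting with it. By Lemma \ref{l.par}, the right-hand sides are $\frac14$-Lipschitz in $\xi$. They are $\frac1{10}$-Lipschitz in the unknowns. So the first coordinate $u_0^i(\xi)$ of the solution satisfies
\begin{equation}\label{e.lip}
|u^i_0(\xi)-u^i_0(\xi')|\le\tfrac3{10}|\xi-\xi'| .
\end{equation}
Taking the separatrices themselves, we see that $(Y,Z^\xi)$ is matched exactly when $\xi$ is a fixed point of
$$
\Phi(\xi)_i=\xi_i-y_i(Z^\xi)+u_0^i(\xi),\qquad i=1,\dots,2k .
$$
By Lemma \ref{l.par} and \eqref{e.lip}, $\Phi$ is $\frac25$-Lipschitz. Moreover $\Phi(0)\to0$ as $Y,Z\to X$. After reducing $\cU$, it is a contraction of the cube $|\xi|\le\xi_0$. With Lemma \ref{l.homeo}, this proves (1).

Lemma \ref{l.homeo} also shows that $\epsilon_0$-equivalence is an equivalence relation on $\cU_1$. So the second part of (2) follows from (1). To prove continuity, let $Y_j\to Y$ and $\kappa(Y_j)\to\xi$, and put $\xi'=\kappa(Y)$. For each $i$, prolong the $i$-th separatrices of $Y_j$ and $X^{\kappa(Y_j)}$ to $\eta$-close paths and pass to the limit. We obtain a path of $Y$ and an $\eta$-close path of $X^\xi$, both starting with the $i$-th separatrix. The same path of $Y$ is also $\eta$-close to a path of $X^{\xi'}$ starting with the $i$-th separatrix, since $(Y,X^{\xi'})$ is matched. By Lemma \ref{l.close}(ii), Lemma \ref{l.par} and \eqref{e.lip},
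$$
\tfrac9{10}|\xi_i-\xi_i'|\le|y_i(X^\xi)-y_i(X^{\xi'})|\le\tfrac3{10}|\xi-\xi'|
$$
for every $i$. Hence $\xi=\xi'$, and (2) is proved.

Stability with $2k$ parameters follows from (2) and the last assertion of Lemma \ref{l.homeo}. Suppose that a map $\kappa'$ gave stability with $m<2k$ parameters. By the Borsuk--Ulam theorem, there would be arbitrarily small $\xi\ne0$ with $\kappa'(X^\xi)=\kappa'(X^{-\xi})$. The flows $X^{\xi}$ and $X^{-\xi}$ would be $\epsilon_0$-equivalent, contrary to (1).
\end{proof}

We now drop the hypotheses of Theorem \ref{ThB} and turn to the converse. We use two known results.

The first is the uniform connecting lemma \cite{h}, \cite{wx}, \cite{w}. Let $z$ be a regular nonperiodic point of a flow $Y$ and let $\cV$ be a neighbourhood of $Y$. Then there are $\tau>0$ and a neighbourhood $\cV'$ of $Y$ such that every small neighbourhood $B$ of $z$ contains a neighbourhood $B'$ of $z$ with the following property. Suppose that $Y'\in\cV'$, that $p,q$ lie outside the tube $Y'_{[0,\tau]}(B)$, and that the positive $Y'$-orbit of $p$ and the negative $Y'$-orbit of $q$ meet $B'$. Then $q$ is on the positive orbit of $p$ for some flow in $\cV$ equal to $Y'$ outside the tube.

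The second is the topological Radon theorem \cite{bb}: a continuous map from an $(m+1)$-dimensional simplex to $\R^m$ takes the same value at two points lying in disjoint faces.

\begin{lemma}\label{l.obst}
Let $\Lambda$ be a robustly transitive attractor. Suppose that it contains a hyperbolic periodic orbit $\gamma$ with a transverse homoclinic orbit, and another hyperbolic periodic orbit or singularity $O$ with
$$
\dim W^u(O)\ge2,\qquad\dim W^u(O)+\dim W^s(\gamma)\le\dim M .
$$
Then $\Lambda$ is not stable with finitely many parameters.
\end{lemma}

\begin{proof}
Suppose that $\kappa:\cU\to\R^m$ gives stability, and put $N=m+2$. We first find a flow in $\cU$ with $N$ distinct orbits going from $O$ to $\gamma$. Assume that some of these connections have already been produced. They accumulate only on $O$ and $\gamma$. Since $\dim W^u(O)\ge2$, there is $z\in W^u(O)\setminus O$ outside them. Let $z'\notin\gamma$ be a homoclinic point of $\gamma$. Both points lie in the attractor, so some orbit passes arbitrarily near $z$ and later arbitrarily near $z'$.

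Choose the constants of the connecting lemma first at $z'$, and then at $z$, allowing at $z$ only perturbations in the neighbourhood $\cV'$ obtained at $z'$. Take the two tubes disjoint from each other, from $O\cup\gamma$ and from the earlier connections. One application at $z$ sends the past orbit of $z$ into the neighbourhood $B'$ of $z'$. A second application at $z'$ joins it to the future orbit of $z'$. This gives a new connection and keeps the earlier ones.

Let $Y_0$ be the flow obtained after $N$ stages. Take a small transverse disc $\Sigma_i$ through a point of the $i$-th connection. The pieces of $W^u(O)$ and $W^s(\gamma)$ which follow this connection cut $\Sigma_i$ in discs $D_i^u$ and $D_i^s$, whose dimensions add up to less than $\dim\Sigma_i$. After a small perturbation preserving the connections, their tangent spaces meet only at zero. Let $W_i$ be a vector field, supported in a small flow box just before $\Sigma_i$, which moves $D_i^u$ in a direction outside the sum of these spaces. Put $Y^t=Y_0+\sum t_iW_i$.

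An immersion is locally injective. Hence, for small $t$, the two discs meet near the $i$-th connection if and only if $t_i=0$. So there is $\epsilon>0$ such that $Y^t$ has an orbit from $O$ to $\gamma$ that is $\epsilon$-close to the $i$-th connection if and only if $t_i=0$. For small $\epsilon$, an $\epsilon$-equivalence preserves $O$ and $\gamma$. Thus, if $Y^t$ and $Y^{t'}$ are $\epsilon$-equivalent, then $t$ and $t'$ have the same zero coordinates.

Apply the Radon theorem to $t\mapsto\kappa(Y^t)$ on the simplex $\{t_i\ge0,\ \sum t_i=\delta\}$, with $\delta$ small. It gives $t,t'$ with disjoint supports and $\kappa(Y^t)=\kappa(Y^{t'})$. These flows are $\epsilon$-equivalent, a contradiction.
\end{proof}

The last ingredient concerns the {\em index} of a hyperbolic periodic orbit, the dimension of its strong stable bundle. A robustly transitive set is {\em strongly homogeneous} if all periodic orbits near it, for all nearby flows, are hyperbolic and have the same index. By \cite{memo} and \cite{zgw}, a strongly homogeneous robustly transitive set with singularities, all hyperbolic, is sectional-hyperbolic for the flow or for its reverse. For an attractor only the first case occurs \cite[Section 2]{cy}.

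\begin{proof}[Proof of Theorem \ref{ThA}]
If $\Lambda$ is sectional-hyperbolic with $\dim F=2$, its singularities are Lorenz-like and Theorem \ref{ThB}(3) applies.

Conversely, suppose that $\Lambda$ is stable with finitely many parameters. Then so is $\Lambda_Y$ for all $Y$ in a neighbourhood $\cU$ of $X$. We take $\cU$ so small that these sets are attractors with hyperbolic singularities. Fix a singularity $\sigma\in\Lambda$.

No flow in $\cU$ has hyperbolic periodic orbits $\gamma,O\subset U$ of different indices. Otherwise a generic nearby flow would have them too. Its attractor would be the homoclinic class of each of them (see \cite{bc} and \cite[Section 2]{cy}), so both would have transverse homoclinic orbits. Lemma \ref{l.obst} would then apply, with $\gamma$ the orbit of smaller index.

A nonhyperbolic periodic orbit can be made hyperbolic, with either of two different indices, by a small perturbation. It follows that $\Lambda_Y$ is strongly homogeneous whenever $Y\in\cU$ has a hyperbolic periodic orbit in $U$. In that case $\Lambda_Y$ is sectional-hyperbolic and the continuation of $\sigma$ is Lorenz-like. So the index of the periodic orbit is $\dim W^s(\sigma)-1$, a number independent of $Y$. Consequently no flow in $\cU$ has a nonhyperbolic periodic orbit in $U$. Thus $\Lambda$ itself is strongly homogeneous, and therefore sectional-hyperbolic.

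Since $\Lambda$ is Lyapunov stable, the theorem of Arbieto, Morales and L\'opez \cite{aml} provides a periodic orbit $\gamma\subset\Lambda$ with a transverse homoclinic orbit. We have $\dim W^s(\gamma)=\dim E+1$ and $\dim W^u(\sigma)=\dim F-1$. If $\dim F\ge3$, Lemma \ref{l.obst} with $O=\sigma$ contradicts stability. Hence $\dim F=2$.
\end{proof}

\end{document}
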